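# ON THE AMOUNT OF INDEPENDENCE THAT FOOLS CIRCUITS OF BOUNDED DEPTH

Claude

*Autonomous unpublished manuscript*

*Summary:* We prove that $k$-wise independent random signs fool every Boolean circuit of size $s$ and depth $d$ with error $\varepsilon$ if $k\ge(C\log s)^{d-1}\left(\log\frac1\varepsilon+(\log\log s)^2\right)$. The exponent $d-1$ was conjectured by Linial and Nisan, while the best exponent known so far was $3d+O(1)$. For fixed depth the bound has the optimal order when $2^{-\sqrt s}\le\varepsilon\le e^{-(\log\log s)^2}$, and for a fixed error it is optimal up to a factor $(\log\log s)^2$. The proof rests on a comparison of second moments, combined with the Schwarz inequality and a counting argument on a sequence of scales.

## 1. Introduction. Statement of the main results.

Braverman's theorem says that a circuit of bounded depth cannot distinguish independent random signs from signs which are independent only in small groups. We first recall its strongest known form.

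Let $\mu$ be the uniform distribution on $\{-1,1\}^n$. A probability measure $\nu$ on this cube is *$k$-wise independent* if every set of at most $k$ coordinates is uniformly distributed under $\nu$. A *circuit* consists of AND and OR gates with arbitrarily many inputs, and its input nodes are *literals*, i.e. functions of the form $\frac12(1\pm x_i)$. Its *size* is the number of its nodes, and its *depth* is the largest number of gates on a path. We identify a node with the 0–1 valued function it computes. The measure $\nu$ *fools* $f$ with error $\varepsilon$ if $|\nu(f=1)-\mu(f=1)|\le\varepsilon$.

Throughout, $d\ge2$, $s\ge16$ and $0<\varepsilon\le\frac12$. The letter $C$ denotes universal constants, not always the same.

**Theorem A. (Braverman [2], Tal [14], Harsha and Srinivasan [4]).** *A $k$-wise independent measure fools all circuits of size $s$ and depth $d$ with error $\varepsilon$ if*
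$$k\ge(C\log s)^{3d+C}\log\tfrac1\varepsilon. \tag{1.1}$$

For $d=2$ the theorem of Bazzi [1] (see also [12]), as refined in [14], gives the better bound $C\log s\cdot\log\frac s\varepsilon$. Linial and Nisan [8], who raised the problem in 1990, conjectured that for a fixed error the right order of $k$ is $(\log s)^{d-1}$. To our knowledge it has remained open whether the exponent in (1.1) can be lowered even to $d+O(1)$ (see the survey [6]), and whether the order $\log^2s$ can be improved for $d=2$. The following result answers both questions.

**Theorem 1. (The Linial–Nisan exponent).** *A $k$-wise independent measure fools all circuits of size $s$ and depth $d$ with error $\varepsilon$ if*
$$k\ge(C\log s)^{d-1}\left(\log\tfrac1\varepsilon+(\log\log s)^2\right). \tag{1.2}$$

Some authors do not count the input nodes in the size. This makes no difference if $\varepsilon\ge2^{-s}$. Indeed, we may first delete all but $\lceil\log_2\frac{4s}\varepsilon\rceil$ literals from the inputs of each gate, and this changes the output with probability at most $\frac\varepsilon4$ under both measures.

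An example of Mansour (see [10]) shows how close (1.2) is to the truth. Fix $d$, let $s$ be large and $2^{-\sqrt s}\le\varepsilon\le\frac14$. Put $b=\lfloor\frac14\log_2s\rfloor^{d-1}$ and $p=\lceil\log_2\frac1\varepsilon\rceil-1$. The event that the product of $b$ signs equals 1 has a circuit of depth $d$ and size at most $\sqrt s$ with an AND gate on the top. Hence the intersection of $p$ such events on disjoint blocks has a circuit of depth $d$ and size at most $s$. Its probability is $2^{-p}>\varepsilon$. It becomes impossible if we condition on the product of all $pb$ signs being $-1$, and the conditional distribution is $(pb-1)$-wise independent. So $k\ge c(d)(\log s)^{d-1}\log\frac1\varepsilon$ is necessary.

Thus for fixed $d$ Theorem 1 determines the order of the smallest admissible $k$ if $2^{-\sqrt s}\le\varepsilon\le e^{-(\log\log s)^2}$. For a fixed error it falls short of the conjectured order by the factor $(\log\log s)^2$, which we could not remove.

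Theorem 1 will be deduced from the next statement, where only an upper bound on some moments of $\nu$ is assumed.

**Theorem 2.** *Let $k$ satisfy (1.2). Let $\nu$ be a probability measure on $\{-1,1\}^n$ and $A\ge1$ a number such that*
$$E_\nu q^2\le A\,E_\mu q^2 \tag{1.3}$$
*for all real polynomials $q$ of degree at most $k/2$. Then every circuit $f$ of size $s$ and depth $d$ satisfies*
$$\nu(f=1)\le A\left(\mu(f=1)+\varepsilon\right). \tag{1.4}$$

Its proof uses three lemmas, for which we need some notation. Write $[n]=\{1,\dots,n\}$, $x_S=\prod_{i\in S}x_i$ and $g=\sum_S\hat g(S)x_S$. The norms of $L^2(\mu)$ and $L^2(\nu)$ are $\|\cdot\|$ and $\|\cdot\|_\nu$.

The *$J$-degree* of $g$ is the largest value of $|S\cap J|$ with $\hat g(S)\ne0$. Equivalently, it is the largest degree of $g$ on the subcubes obtained by fixing the variables outside $J$. A *$\theta$-random* subset contains each element independently with probability $\theta$. The symbols $\mathbf P$ and $\mathbf E$ refer to such auxiliary randomness.

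**Lemma 1.** *Let $J$ be a $\theta$-random subset of a set $I\subset[n]$, and let $g$ be a random function whose $J$-degree is always at most $t$. If $K\ge t/\theta$, then*
$$\sum_{S:\,|S\cap I|>K}\left(\mathbf E\hat g(S)\right)^2\le\exp\left\{-\left(\sqrt{\theta K}-\sqrt t\right)^2\right\}\mathbf E\|g\|^2. \tag{1.5}$$

The second lemma is the main step.

**Lemma 2.** *Let $w\ge2$ and $m\le e^w$. Let $T_1,\dots,T_m$ be 0–1 valued functions such that $T_j$ depends only on the variables in a set $V_j$ with $|V_j|\le w$, and let $T_m=1$, $V_m=\emptyset$. Put*
$$h_j=T_j\prod_{l<j}(1-T_l),\qquad D=Cw\left(\log\tfrac1\varepsilon+\log^2w\right).$$
*Then there are polynomials $y_{jl}$, $1\le l<j\le m$, of degree at most $D$ such that $\|y_{jl}\|\le e^D$, $y_{jl}$ vanishes wherever $T_jT_l$ does, and*
$$\sum_{j=1}^m\Big\|T_j-\sum_{l<j}y_{jl}-h_j\Big\|^2\le\varepsilon^2. \tag{1.6}$$

To see its role, observe that the polynomial $T_j-\sum_{l<j}y_{jl}$ equals 1 on the whole set $\{h_j=1\}$. Hence its second moment bounds the probability of this set under any measure.

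The third lemma deals with the lower layers of a circuit. Take a circuit with output node $g$, and order the inputs of each gate. A *path* is a sequence $\pi=(g_0,\dots,g_b)$, $b\ge0$, where $g_0=g$ and $g_{i+1}$ is an input of $g_i$. Its *path function* $H_\pi$ is the indicator of the following event: $g=1$, and for each OR gate $g_i$, $i<b$, the node $g_{i+1}$ is the first input of $g_i$ with value 1. A circuit of size $s$ and depth $d$ has at most $s^d$ paths.

**Lemma 3.** *Let $g$ be a circuit of size at most $s$ and depth at most $d$, and let $J$ be a $\theta$-random subset of $[n]$. Let $v$ be a random function which vanishes wherever $g$ does, and for which all products $H_\pi v$ have $J$-degree at most $t$. Put $K=4t/\theta$ and*
$$\tilde v=\sum_{|S|\le K}\mathbf E\hat v(S)\,x_S. \tag{1.7}$$
*If (1.3) holds for all polynomials of degree at most $K+1$, then*
$$\|(1-g)\tilde v\|_\nu\le\sqrt A\,s^de^{-t/2}\left(\mathbf E\|v\|^2\right)^{1/2}. \tag{1.8}$$

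The scheme of the proof resembles that of Major's work [11] on the multivariate Hoeffding inequality. There a probability is bounded through a moment, in a way which remains valid for distributions with smaller moments. The moment is written as a sum over diagrams, each term is bounded by the Schwarz inequality, and the diagrams are counted. Here certain indices, called candidates, play the role of the diagrams. One application of this scheme would lose a power of $s$. The new point is to apply it on each dyadic scale, where the number of candidates is balanced by the gain in Lemma 1. Major's inequality itself is needed only in Section 3.

Several other ingredients have a known origin. The decomposition by the first true term and the use of squares come from the proofs of Bazzi [1] and Razborov [12]. Lemma 1 is a form of the relation between restrictions and Fourier tails found by Linial, Mansour and Nisan [7]. Our count (2.3) is a pointwise variant of the bound of Lovett, Wu and Zhang [9] on the number of useful indices of a decision list.

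Finally we recall a form of the switching lemma. It was obtained by Rossman [13], building on Håstad [5], and it also follows from the main theorem of [3] by unfolding the circuit into a formula.

**Theorem B. (Switching lemma).** *There is a universal constant $C_0\ge1$ with the following property. Let $g$ be a circuit of size at most $s$ and depth at most $d'$, $d'\ge1$. Choose a $\theta$-random set $J$, and give independent uniform values to the variables outside $J$. Then for every positive integer $u$ the restricted function has a decision tree of depth at most $u$, except with probability at most $\left(\theta\,C_0^{d'}(\log s)^{d'-1}\right)^u$.*

Section 2 contains the proofs, apart from an interpolation estimate which is left to the Appendix. In Section 3 we comment on the results and extend them to measures which are only approximately $k$-wise independent.

## 2. Proofs of the results.

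*Proof of Lemma 1.* Since $\hat g(S)=0$ if $|S\cap J|>t$, the Schwarz inequality gives
$$(\mathbf E\hat g(S))^2\le\mathbf P(|S\cap J|\le t)\,\mathbf E\hat g(S)^2.$$
If $|S\cap I|>K$, then $|S\cap J|$ is binomial with mean $\lambda>\theta K\ge t$. For $0<z\le1$,
$$\mathbf P(|S\cap J|\le t)\le z^{-t}\,\mathbf Ez^{|S\cap J|}\le\exp\left\{t\left(\tfrac1z-1\right)-\lambda(1-z)\right\}.$$
The choice $z=\sqrt{t/\lambda}$ (or $z\to0$ if $t=0$) gives the bound $\exp\{-(\sqrt\lambda-\sqrt t)^2\}$. Summation over $S$ yields (1.5).

*Proof of Lemma 2.* The proof has four steps.

*a) The candidates and their number.* For $R\subset[n]$ let $\iota(x,R)$ be the smallest index $l$ such that $T_l(x)=1$ and $V_l\cap R=\emptyset$. It exists because $l=m$ qualifies, and it does not depend on the variables in $R$. Define the following functions of $x$:
$$c_j(R)=\mathbf 1\{\iota(x,R\setminus V_j)=j\},\qquad \chi_{jl}(R)=T_j(x)\,\mathbf 1\{\iota(x,R\setminus V_j)=l\},\quad l<j.$$
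If $c_j(R)=1$ at $x$, we call $j$ a *candidate*. This means that $T_j(x)=1$, and $V_l$ meets $R\setminus V_j$ for all $l<j$ with $T_l(x)=1$. Hence $c_j(R)$ is increasing in $R$, and $c_j(\emptyset)=h_j$. Neither $c_j(R)$ nor $\chi_{jl}(R)$ depends on the variables in $R\setminus V_j$. Moreover,
$$T_j=c_j(R)+\sum_{l<j}\chi_{jl}(R),\qquad \chi_{jl}(R)\le c_l(R). \tag{2.1}$$
To check the inequality, note that $\iota(x,R\setminus V_j)=l$ implies $R\setminus V_j\subset R\setminus V_l$, and therefore $\iota(x,R\setminus V_l)=l$.

Let $U_1,\dots,U_n$ be independent and uniform on $[0,1]$. Put $J(\theta)=\{i:U_i\le\theta\}$ and $\varphi_j(\theta)=\mathbf Ec_j(J(\theta))$. The event $\iota(x,J(\theta))=j$ occurs if and only if $j$ is a candidate and $J(\theta)\cap V_j=\emptyset$. These two events are independent, so
$$(1-\theta)^{|V_j|}\varphi_j(\theta)=\mathbf P\big(\iota(x,J(\theta))=j\big). \tag{2.2}$$
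The right-hand sides add up to 1. Thus $\sum_j\varphi_j(\theta)\le(1-\theta)^{-w}\le e^{2w\theta}$ for $\theta\le\frac12$. For $\theta\ge\frac12$ the sum is at most $m\le e^{2w\theta}$. We have proved that at every point $x$
$$\sum_j\varphi_j(\theta)\le e^{2w\theta},\qquad 0\le\theta\le1. \tag{2.3}$$

*b) A telescopic sum.* Define the integer $L$ by $40w\le2^L<80w$. Put $\theta_i=2^{i-L}$ and $J_i=J(\theta_i)$ for $0\le i\le L$, so that $J_L=[n]$. Let $r=\lceil\log\frac2\varepsilon\rceil$ and $\tau_p=(1+\frac pr)\theta_0$, $0\le p\le r$.

The function $h_j=\varphi_j(0)$ can be extrapolated from the values $\varphi_j(\tau_p)$. We show in the Appendix that there are real numbers $\gamma_0,\dots,\gamma_r$ such that, at every point $x$,
$$\sum_p\gamma_p=1,\qquad\sum_p|\gamma_p|\le e^{3r},\qquad\sum_j\Big|h_j-\sum_p\gamma_p\varphi_j(\tau_p)\Big|\le e^{-r}. \tag{2.4}$$

For an array $Y=(Y_{jl})_{l<j}$ of random functions put
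$$N(Y)=\Big(\sum_{j,l}\mathbf E\|Y_{jl}\|^2\Big)^{1/2},\qquad \sigma_j(Y)=\mathbf E\sum_{l<j}Y_{jl}.$$
For $R'\subset R$ define the array $b(R',R)$ by $b_{jl}(R',R)=c_j(R)\chi_{jl}(R')$. Its entries take the values 0 and 1. By (2.1) and monotonicity,
$$\sum_{l<j}b_{jl}(R',R)=c_j(R)-c_j(R'),\qquad b_{jl}(R',R)\le c_j(R)c_l(R). \tag{2.5}$$
Let
$$B^1=\sum_p\gamma_p\,b(J(\tau_p),J_1),\qquad B^i=b(J_{i-1},J_i),\quad 2\le i\le L.$$
Since $J_0\subset J(\tau_p)\subset J_1$, for all $i$ the function $B^i_{jl}$ does not depend on the variables in $J_{i-1}\setminus V_j$. Formulas (2.3), (2.4) and (2.5) give
$$N(B^i)\le e^{3r+w\theta_i},\qquad\sum_{i=1}^L\sigma_j(B^i)=\varphi_j(1)-\sum_p\gamma_p\varphi_j(\tau_p). \tag{2.6}$$

*c) Truncation on each scale.* Call an array $Y$ *$i$-admissible* if it is determined by $J_i$, and $Y_{jl}$ vanishes wherever $c_j(J_i)c_l(J_i)$ does. For such an array the Schwarz inequality gives at every point
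$$\sigma_j(Y)^2\le\Big(\mathbf E\sum_lc_l(J_i)\Big)\Big(\mathbf E\sum_lY_{jl}^2\Big).$$
The first factor was counted in (2.3). Integration and summation over $j$ lead to our basic estimate
$$\Big(\sum_j\|\sigma_j(Y)\|^2\Big)^{1/2}\le e^{w\theta_i}N(Y). \tag{2.7}$$

Define the numbers
$$a_i=4r+2w\theta_i+i,\qquad K_0=0,\qquad\sqrt{K_i}=\sqrt{K_{i-1}}+\sqrt{2a_i/\theta_{i-1}}, \tag{2.8}$$
and the sets $I^i_{jl}=J_i\setminus(V_j\cup V_l)$. Starting from $Y^0=0$, put
$$Z^i=\mathbf E\left(Y^{i-1}+B^i\mid J_i\right),\qquad 1\le i\le L,$$
and obtain $Y^i_{jl}$ from $Z^i_{jl}$ by deleting the Fourier terms with $|S\cap I^i_{jl}|>\theta_iK_i$.

This truncation acts only on the variables in $I^i_{jl}$. The function $c_j(J_i)c_l(J_i)$ does not depend on them, so multiplication by it commutes with the truncation. It follows by induction, using (2.5) and monotonicity, that $Z^i$ and $Y^i$ are $i$-admissible. Conditional expectation and truncation do not increase the norm $N$. Therefore
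$$N(Y^i)\le N(Y^{i-1}+B^i)\le i\,e^{3r+w\theta_i}. \tag{2.9}$$

Given $J_i$, the set $I^{i-1}_{jl}$ is a $\frac12$-random subset of $I^i_{jl}$. The $I^{i-1}_{jl}$-degree of $Y^{i-1}_{jl}+B^i_{jl}$ is at most $\theta_{i-1}K_{i-1}$. So Lemma 1 applies conditionally on $J_i$ with $\theta=\frac12$, $K=\theta_iK_i$ and $t=\theta_{i-1}K_{i-1}$. By (2.8) we have $(\sqrt{\theta K}-\sqrt t)^2=2a_i$, whence
$$N(Z^i-Y^i)\le e^{-a_i}N(Y^{i-1}+B^i).$$
Together with (2.7) and (2.9) this yields
$$\Big(\sum_j\|\sigma_j(Z^i-Y^i)\|^2\Big)^{1/2}\le i\,e^{3r+2w\theta_i-a_i}=i\,e^{-i}e^{-r}. \tag{2.10}$$

*d) The polynomials.* The array $Y^L$ is not random. Put $y_{jl}=Y^L_{jl}+\chi_{jl}([n])$. This function vanishes wherever $T_jT_l$ does. Since $\sigma_j(Z^i)=\sigma_j(Y^{i-1})+\sigma_j(B^i)$, formulas (2.1) and (2.6) imply
$$T_j-\sum_{l<j}y_{jl}=\varphi_j(1)-\sigma_j(Y^L)=\sum_p\gamma_p\varphi_j(\tau_p)+\sum_{i=1}^L\sigma_j(Z^i-Y^i).$$
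By (2.4), (2.10) and $\sum_i ie^{-i}<1$, the square root of the left-hand side of (1.6) is at most $2e^{-r}\le\varepsilon$.

The function $\chi_{jl}([n])$ depends only on the variables in $V_j$. Hence the degree of $y_{jl}$ is at most $K_L+2w$, where
$$\sqrt{K_L}\le\sum_{i=1}^L\left(\sqrt{80w(8r+2i)2^{1-i}}+\sqrt{8w}\right)\le C\sqrt w\left(\sqrt r+L\right). \tag{2.11}$$
So the degree is at most $D$. Finally, (2.9) gives $\|y_{jl}\|\le1+Le^{3r+w}\le e^D$. Lemma 2 is proved.

*Proof of Lemma 3.* If $H_\pi=1$ at some point, then all nodes of $\pi$ have value 1 there. Let $\pi'$ run over the extensions of $\pi$ by one node. If $\pi$ ends in an AND gate, then $H_{\pi'}=H_\pi$ for each $\pi'$. If it ends in an OR gate, then $H_\pi=\sum_{\pi'}H_{\pi'}$. Let $q_\pi$ be the polynomial obtained from $H_\pi v$ by the linear operation (1.7). These polynomials satisfy the same identities, and $q_{(g)}=\tilde v$ because $gv=v$.

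Call a path *complete* if it ends in a literal, and denote this literal by $\ell_\pi$. We claim that if the last node of $\pi$ has value 0 at $x$, then
$$|q_\pi(x)|\le\sum_{\pi''}(1-\ell_{\pi''}(x))\,|q_{\pi''}(x)|,$$
where $\pi''$ runs over the complete paths beginning with $\pi$. This is clear for complete paths, and it follows for the others by backward induction. Indeed, an AND gate with value 0 has an input with value 0, and all inputs of an OR gate with value 0 have value 0. In particular,
$$(1-g)|\tilde v|\le\sum_{\pi\text{ complete}}|(1-\ell_\pi)q_\pi|\quad\text{on the whole cube.} \tag{2.12}$$

The polynomial $(1-\ell_\pi)q_\pi$ has degree at most $K+1$. It equals $(1-\ell_\pi)(q_\pi-\mathbf E(H_\pi v))$, because $(1-\ell_\pi)H_\pi=0$. Hence (1.3) and Lemma 1 give
$$\|(1-\ell_\pi)q_\pi\|_\nu\le\sqrt A\,\|q_\pi-\mathbf E(H_\pi v)\|\le\sqrt A\,e^{-t/2}\left(\mathbf E\|v\|^2\right)^{1/2}.$$
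The sum in (2.12) has at most $s^d$ terms, so (1.8) follows.

*Proof of Theorem 2.* We distinguish two cases.

- If $\varepsilon\ge1/s$, we write $f$ or $1-f$ as the OR of circuits $g_1,\dots,g_M$, $M<s$, of size at most $s$ and depth at most $d'=d-1$.
- If $\varepsilon<1/s$, we put $M=1$, $g_1=f$ and $d'=d$.

In both cases let $g_{M+1}=1$ and $G_j=g_j\prod_{l<j}(1-g_l)$. The sets $\{G_j=1\}$ form a partition of the cube, and $f=\sum_{j\in\mathcal J}G_j$ for some index set $\mathcal J$.

By De Morgan's rules $1-g_j$ has a circuit of the same size and depth as $g_j$. The circuits $g_j$ and $1-g_j$, $j\le M$, have at most $2s^{d+1}$ path functions altogether. The function of a path with one node is the circuit itself. Any other path function is a conjunction of nodes of depth at most $d'-1$ and of their negations. So every path function has a circuit of depth at most $d'$ and size at most $2s+1$. Put
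$$\eta=\frac\varepsilon{10},\qquad u=\left\lceil(d+3)\log\frac s\eta\right\rceil,\qquad\frac1\theta=e\,C_0^{d'}\left(\log(2s+1)\right)^{d'-1},$$
and let $J$ be a $\theta$-random subset of $[n]$. A subcube obtained by fixing the variables outside $J$ is called *good* if all these path functions have decision trees of depth at most $u$ on it. By Theorem B a random subcube fails to be good with probability at most $2s^{d+1}e^{-u}\le\eta^2/s$.

We define random functions $v_{jl}$, $1\le l\le j\le M+1$, and put $F_j=1-\sum_{l\le j}v_{jl}$. On the subcubes which are not good all $v_{jl}$ are zero. On a good subcube let $v_{jj}=1-g_j$, and define the remaining functions as follows.

If $\varepsilon<1/s$, put $v_{21}=f$ and $D=u$. Then $F_j=G_j$ on the subcube.

If $\varepsilon\ge1/s$, take decision trees of depth at most $u$ for $g_1,\dots,g_M$ on the subcube. List the indicators of their accepting leaves tree by tree, and end the list with the constant 1, regarded as the only leaf of $g_{M+1}$. The list has $m\le s2^u\le e^{2u}$ members. Apply Lemma 2 on the subcube with $w=2u$ and error $\eta$, and let $D\ge w$ be the degree bound it provides. For $l<j$ put $v_{jl}=\sum y_{TT'}$, where $T$ and $T'$ run over the accepting leaves of $g_j$ and $g_l$, respectively. Different leaves of one tree are disjoint, so $y_{TT'}=0$ for such a pair. Consequently
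$$F_j-G_j=\sum_{T}\Big(T-\sum_{T'\text{ before }T}y_{TT'}-h_T\Big),$$
where $T$ runs over the accepting leaves of $g_j$. The terms of this sum have disjoint supports. Thus by (1.6) the mean of $\sum_j(F_j-G_j)^2$ on the subcube is at most $\eta^2$. The norm of $v_{jl}$ on the subcube is at most $m^2e^D\le e^{3D}$.

On the other subcubes $\sum_j(F_j-G_j)^2\le s$. So in both cases
$$\sum_j\mathbf E\|F_j-G_j\|^2\le2\eta^2,\qquad\mathbf E\|v_{jl}\|^2\le e^{6D}. \tag{2.13}$$
For $l<j$ the function $v_{jl}$ vanishes wherever $g_l$ does, and $v_{jj}$ vanishes wherever $1-g_j$ does. In particular, $v_{M+1,M+1}=0$. The product of any $v_{jl}$ with any of our path functions has $J$-degree at most $D+u\le2D$.

We apply Lemma 3 with $t=8D$, that is with $K=32D/\theta$. If $\varepsilon\ge1/s$, then
$$D\le Cd^3\log s\left(\log\tfrac1\varepsilon+(\log\log s)^2\right),\qquad 1/\theta\le C^d(\log s)^{d-2}.$$
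If $\varepsilon<1/s$, then $D\le Cd\log\frac1\varepsilon$ and $1/\theta\le C^d(\log s)^{d-1}$. Hence $K+1\le k/2$ in both cases, provided that the constant in (1.2) is large enough.

On the set $\{G_j=1\}$ the functions $g_1,\dots,g_{j-1}$ and $1-g_j$ all vanish. Therefore Lemma 3 gives $\|G_j\tilde v_{jl}\|_\nu\le\sqrt A\,s^de^{-D}$ for all $l\le j$. Since $1=\tilde F_j+\sum_{l\le j}\tilde v_{jl}$ and $s^{d+2}e^{-D}\le\eta$, we obtain
$$\sqrt{\nu(f=1)}=\Big\|\sum_{j\in\mathcal J}G_j\Big\|_\nu\le\Big(\sum_{j\in\mathcal J}\|\tilde F_j\|_\nu^2\Big)^{1/2}+\sqrt A\,\eta.$$
By (1.3), $\|\tilde F_j\|_\nu^2\le A\|\tilde F_j\|^2\le A\,\mathbf E\|F_j\|^2$. Now (2.13) and the triangle inequality yield
$$\sqrt{\nu(f=1)}\le\sqrt A\left(\sqrt{\mu(f=1)}+3\eta\right).$$
This implies (1.4), because $6\eta+9\eta^2\le\varepsilon$.

*Proof of Theorem 1.* If $\nu$ is $k$-wise independent, then $E_\nu x_S=E_\mu x_S$ for $|S|\le k$. Hence (1.3) holds with $A=1$. It remains to apply Theorem 2 to $f$ and to $1-f$.

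## 3. Some comments on the results.

Let us compare the proof with the earlier ones. For $d=2$ the argument of [12] also approximates the functions $h_j$ by polynomials, but it adds up the errors by the triangle inequality. Each error must then be as small as a negative power of $s$, and this costs the second factor $\log s$. In formula (2.7) the number of terms is replaced by the expected number $e^{2w\theta}$ of candidates. This number is large only for large $\theta$, and then Lemma 1 is correspondingly stronger.

For $d\ge3$ the proofs of Theorem A multiply an $L^2$-approximation by a probabilistic polynomial, and the large values of the latter have to be compensated by a higher degree. Lemma 3 needs no such product, since it uses only linear identities.

The term $(\log\log s)^2$ enters in (2.11). Each of the $L$ scales increases $\sqrt{K_i}$ by a constant multiple of $\sqrt w$, and $L$ is of order $\log w$. We do not know whether this loss is necessary.

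Since Theorem 2 requires only an inequality between moments, exact independence can be weakened. For this we use the following result, which is Theorem 2 of [11] in our notation.

**Theorem C. (Major's inequality).** *If $Z=\sum_{|S|=a}\hat Z(S)x_S$ with $a\ge1$, then for all positive integers $p$*
$$E_\mu Z^{2p}\le1\cdot3\cdots(2ap-1)\left(\frac{\|Z\|^2}{a!}\right)^p.$$

**Theorem 3.** *Let the integer $k$ satisfy (1.2), let $\nu$ be any probability measure on $\{-1,1\}^n$, and put $\beta_a=\big(\sum_{|S|=a}(E_\nu x_S)^2\big)^{1/2}$. Then $\nu$ fools all circuits of size $s$ and depth $d$ with error*
$$\varepsilon+5\sum_{a=1}^k(ek)^{a/2}\beta_a.$$

*Proof of Theorem 3.* Let $\|\cdot\|_p$ be the norm of $L^p(\mu)$. The inequalities $1\cdot3\cdots(2ap-1)\le(ap)^{ap}$ and $a!\ge(a/e)^a$ turn Theorem C into $\|Z\|_{2p}\le(ep)^{a/2}\|Z\|$. Let $q$ have degree at most $k/2$. Applying this bound to the homogeneous parts of $q$ we get
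$$\|q\|_4^2\le\sum_{0\le a\le k/2}(2e)^a\,\|q\|^2\le e^k\|q\|^2.$$
Put $Z_a=\sum_{|S|=a}(E_\nu x_S)x_S$. Then $E_\nu q^2=\|q\|^2+\sum_{a=1}^kE_\mu Z_aq^2$, and by Hölder's inequality
$$|E_\mu Z_aq^2|\le\|Z_a\|_{2k}\,\|q\|^{2-2/k}\,\|q\|_4^{2/k}\le e\,(ek)^{a/2}\beta_a\|q\|^2.$$
So (1.3) holds with $A=1+e\sum_{a=1}^k(ek)^{a/2}\beta_a$. Theorem 2, applied to $f$ and $1-f$, gives the error bound $\varepsilon+\frac32(A-1)$, which completes the proof.

## Appendix

*Proof of Relation (2.4).* Fix the point $x$. Each $\varphi_j(\theta)$ is a polynomial in $\theta$. We first show that
$$\sum_j|\varphi_j(z)|\le3\quad\text{for all complex }z\text{ with }|z|\le\frac1{4w}. \tag{A1}$$

Consider any finite list of sets with at most $w$ elements each, whose last member is empty. Let the polynomial $P_j(\theta)$ be the probability that the $j$-th set is the first one disjoint from $J(\theta)$. We claim that $\sum_j|P_j(z)|\le2$ for $|z|\le\frac1{4w}$, and we use induction on the length of the list. If the first set is empty, then the sum equals 1.

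Otherwise let the first set be $\{i_1,\dots,i_a\}$. It is disjoint from $J(\theta)$ with probability $(1-\theta)^a$. For $1\le b\le a$, its first element belonging to $J(\theta)$ is $i_b$ with probability $(1-\theta)^{b-1}\theta$. Under this condition we may delete the sets containing $i_b$ and remove $i_1,\dots,i_{b-1}$ from the others. This leaves a shorter list of the same kind. Hence
$$\sum_j|P_j(z)|\le(1+|z|)^w(1+2w|z|)\le\tfrac32e^{1/4}<2.$$

Apply the claim to the list of the sets $V_j$ with $T_j(x)=1$. Formula (2.2) is an identity between polynomials, and $|1-z|^{-|V_j|}\le\frac43$ in our disc. This proves (A1).

Now let
$$\gamma_p=\prod_{p'\ne p}\frac{\tau_{p'}}{\tau_{p'}-\tau_p}$$
be the coefficients of Lagrange interpolation at the point 0 with nodes $\tau_0,\dots,\tau_r$. Their sum is 1, and $|\gamma_p|\le\frac{(2r)^r}{p!\,(r-p)!}$. So $\sum_p|\gamma_p|\le\frac{(4r)^r}{r!}\le(4e)^r\le e^{3r}$. By the residue theorem
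$$\varphi_j(0)-\sum_p\gamma_p\varphi_j(\tau_p)=\frac1{2\pi i}\oint_{|z|=1/(4w)}\frac{\varphi_j(z)}z\prod_{p=0}^r\frac{\tau_p}{\tau_p-z}\,dz.$$
Since $\tau_p\le\frac1{20w}$, each factor of the product has absolute value at most $\frac14$ on this circle. By (A1) the absolute values of the left-hand sides add up to at most $3\cdot4^{-r-1}\le e^{-r}$. As $\varphi_j(0)=h_j$, relation (2.4) follows.
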